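\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Remark}[Lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jp}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\QED}{\mbox{}\hfill$\Box$\medskip}

\begin{document}

\begin{center}
{\LARGE Orbital stability of periodic waves for the defocusing\\[1ex]
nonlinear Schr\"odinger equation under\\[1ex] almost periodic perturbations}
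\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
The periodic waves of the defocusing cubic Schr\"odinger equation are known
to be orbitally stable under periodic perturbations. We consider almost
periodic perturbations, with frequencies in a prescribed group. We show that
a periodic wave is orbitally stable under smooth perturbations of this kind,
uniformly on the line and for all times, if and only if the group satisfies a
Diophantine condition. In that case the distance to the orbit is bounded
linearly in terms of the initial perturbation, and the solution is almost
periodic in space and time. The proof of stability combines Birkhoff
coordinates with estimates on spectral gaps which are uniform in the period.
The converse rests on a sum rule.
\end{abstract}

\noindent{\bf Keywords:} Nonlinear Schr\"odinger equation, periodic waves,
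orbital stability, almost periodic solutions, small divisors

\section{Introduction}\label{s:1}

We consider the defocusing nonlinear Schr\"odinger (NLS) equation
\begin{equation}\label{nls}
 iU_t+U_{xx}-|U|^2U=0,\qquad x\in\R,\quad t\in\R.
\end{equation}
Up to Galilean transformations and dilations, its periodic travelling waves
have the form $U(x,t)=e^{-it}W(x)$, where
\begin{equation}\label{wave}
 W''+W-|W|^2W=0,\qquad W(x)=e^{ipx}V(x),\qquad V(x+T)=V(x).
\end{equation}
Here $p\in\R$, the modulus $|W|$ is not constant, and $T$ is its minimal
period. We fix such a wave, of arbitrary amplitude. Since \eqref{nls} commutes
with phase rotations and translations, we measure the distance to the wave by
\[
 d_m(U)=\inf_{\phi,y\in\R}\|U-e^{i\phi}W(\cdot-y)\|_{m,\infty},\qquad
 \|f\|_{m,\infty}=\max_{l\le m}\|\partial_x^lf\|_{L^\infty(\R)}.
\]

Gallay and H\u{a}r\u{a}gu\c{s} \cite[Theorem 1]{GH} proved that $W$ is
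orbitally stable in $H^1$ among solutions with the same period $T$ and the
same Floquet multiplier $e^{ipT}$. They left open the case of non-periodic
perturbations. Periods which are multiples of $T$ were later treated with
higher conserved quantities by Bottman, Deconinck and Nivala \cite{BDN} and,
for cnoidal waves, by Gallay and Pelinovsky \cite{GP}. Recent work on
non-periodic perturbations concerns those which {\em decay} at infinity.
Bukieda and de Rijk \cite{BR} obtained stability of the cnoidal waves of the
Korteweg--de Vries (KdV) equation up to a phase that depends on $x$, and Fan,
Li, Yang and Zhang \cite{FLYZ} computed long-time asymptotics for \eqref{nls}
on finite-genus backgrounds.

Less is known without decay or periodicity. Klaus \cite{Kl} established global
well-posedness of \eqref{nls} in a large space of bounded functions. For
analytic quasi-periodic data with Diophantine frequencies which are
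{\em close to zero}, global almost periodic solutions were constructed in
\cite{DG,BDGL} for KdV, and by Fillman, Li, Luki\'c and Zhou \cite{FLLZ} for
\eqref{nls}. We are not aware of a stability result for the waves \eqref{wave}
under such perturbations.

In this paper we determine for which sets of frequencies the theorem of
\cite{GH} extends to smooth almost periodic perturbations. By a
{\em frequency group} we mean a countable subgroup $\Gamma\subset\R$ containing
$2\pi/T$, together with a {\em length} $\ell$. This is an even subadditive
function on $\Gamma$ such that $\ell(0)=0$ and, for some $\Lambda>0$,
\[
 \ell(\xi)\ge1,\qquad |\xi|\le\Lambda\,\ell(\xi)\qquad\hbox{for all }\xi\ne0.
\]
We call $\Gamma$ {\em Diophantine}, with exponent $\tau\ge0$, if there is
$\kappa>0$ such that
\begin{equation}\label{dio}
 |\xi|\ge\kappa\,\ell(\xi)^{-\tau}\qquad\hbox{for all }\xi\in\Gamma\setminus\{0\}.
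\end{equation}
With $\jp\xi=1+\ell(\xi)$, we consider the initial data
\begin{equation}\label{data}
 U(x,0)=W(x)+e^{ipx}R(x),\qquad R(x)=\sum_{\xi\in\Gamma}\hat R(\xi)e^{i\xi x},
 \qquad |R|_s=\sum_{\xi\in\Gamma}\jp\xi^s|\hat R(\xi)|.
\end{equation}
The main example is $\Gamma=\{j\cdot\nu : j\in\Z^d\}$, where $\nu\in\R^d$,
$\nu_1=2\pi/T$, and $\ell(\xi)=\min\{|j|_1: j\cdot\nu=\xi\}$. If
$R(x)=\mathcal R(\nu x)$ with $\mathcal R\in C^r(\T^d)$ and $r\ge s+d$, then
$|R|_s\le C\|\mathcal R\|_{C^r}$. Condition \eqref{dio} holds for almost every
$(\nu_2,\dots,\nu_d)$.

A {\em solution} of \eqref{nls} is a distributional solution for which $U$ and
$U_x$ are bounded on $\R\times I$ for each compact time interval $I$. Our main
result is the following.

\begin{Theorem}\label{th1}
{\rm (Orbital stability for Diophantine frequencies)}\\
Let $\Gamma$ be Diophantine with exponent $\tau$, let $m\ge2$ be an integer,
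and set $s=90(\tau+2)+5m$. There are constants $C_0,\epsilon_0>0$ such that,
if $|R|_s\le\epsilon_0$, equation \eqref{nls} has a unique global solution with
initial data \eqref{data}, and
\begin{equation}\label{main}
 d_m(U(\cdot,t))\le C_0|R|_s\qquad\hbox{for all }t\in\R.
\end{equation}
Moreover $U$ is a Bohr almost periodic function of $(x,t)$, and the frequencies
of $x\mapsto e^{-ipx}U(x,t)$ belong to $\Gamma$.
\end{Theorem}

The arithmetic condition is necessary, even for a much weaker conclusion.

\begin{Theorem}\label{th2}
{\rm (Necessity of the Diophantine condition)}\\
There is $\delta_0>0$, depending only on $W$, with the following property. Let
$\Gamma$ be a frequency group and let $s,\epsilon,K>0$. Suppose that, whenever
$|R|_s\le\epsilon$ and $|R|_r<\infty$ for all $r$, the data \eqref{data} give
rise to a solution such that
\[
 d_0(U(\cdot,t))\le\delta_0,\qquad \|U(\cdot,t)\|_{4,\infty}\le K
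 \qquad\hbox{for all }t\ge0.
\]
Then $\Gamma$ is Diophantine with exponent $3s$.
\end{Theorem}

\noindent{\bf Remarks}\\
{\bf 1.} Fix $m\ge4$. By Theorems \ref{th1} and \ref{th2}, the wave is
orbitally stable for the distance $d_m$, under perturbations which are small in
some norm $|\cdot|_s$, {\em if and only if} $\Gamma$ is Diophantine. The
regularity needed is comparable to the Diophantine exponent. Our value of $s$
is generous, and we do not determine the optimal one.\\[1mm]
{\bf 2.} In \eqref{main}, as in \cite{GH}, one phase and one translation serve
for the whole line. No spatial modulation is needed.\\[1mm]
{\bf 3.} Theorem \ref{th1} covers smooth periodic perturbations of almost every
period and Floquet exponent. It also covers groups which are not finitely
generated. For instance, $\Gamma=\bigcup_{n\ge0}2^{-n}(2\pi/T)\Z$ is Diophantine
for the length $\ell(\xi)=|\xi|+2^n$, where $\xi\neq0$ and $n$ is minimal. This
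gives limit periodic perturbations with polynomially decaying
coefficients.\\[1mm]
{\bf 4.} Theorem \ref{th1} also holds for plane waves and for $W=0$, see
Remark \ref{plane}. For periodic perturbations there is no loss of regularity,
see Remark \ref{H1}.

\medskip
Section \ref{s:2} describes the Zakharov--Shabat system associated with the
wave, which has two open spectral gaps. In Section \ref{s:3} we prove Theorem
\ref{th1}. We first take periodic data of large period, whose solutions move on
a torus in the Birkhoff coordinates of Gr\'ebert and Kappeler \cite{GK}. The two
symmetries compensate the rotation of the two large coordinates, and rotating
any other coordinate moves the solution by an amount controlled by the
corresponding gap. The gaps are estimated by a finitely smooth version of
Eliasson's almost reducibility scheme \cite{El} (see also \cite{CCYZ}). We give
this scheme in full, because we need uniformity in the period. The use of
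periodic approximations with a quotient length comes from Damanik, Goldstein
and Luki\'c \cite{DGL}, and the product in \eqref{craig} goes back to Craig
\cite{Cr}.

Theorem \ref{th2} is proved in Section \ref{s:4}. There we use the fifth
conserved quantity as a Lyapunov functional, an idea found in \cite{BDN,GP} and,
for KdV, in \cite{La}.

\section{Spectral properties of the periodic waves}\label{s:2}

The Lie algebra $su(1,1)$ consists of the matrices
\[
 A=\begin{pmatrix}-i\alpha&\beta\\ \bar\beta&i\alpha\end{pmatrix},\qquad
 \alpha\in\R,\quad\beta\in\mathbb C,\qquad \|A\|=|\alpha|+|\beta|.
\]
We write $\sigma_3={\rm diag}(1,-1)$. If $A:\R\to su(1,1)$ is continuous and
periodic, the system $\psi'=A\psi$ has solutions of the form $\psi=(u,\bar u)$,
and $\vartheta=-2\arg u$ satisfies
\begin{equation}\label{prufer}
 \vartheta'=2\alpha-2\Im(\beta e^{i\vartheta}).
\end{equation}
We denote by $\rho(A)=\lim_{x\to\infty}\vartheta(x)/x$ the rotation number, and
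by $\gamma(A)\ge0$ the Lyapunov exponent. For a constant matrix,
$\rho(A)=2\,{\rm sign}(\alpha)(\alpha^2-|\beta|^2)_+^{1/2}$.

A periodic change of variables $\psi=Z(x)\tilde\psi$, with $Z(x)\in SU(1,1)$,
{\em transforms} $A$ into $\tilde A=Z^{-1}AZ-Z^{-1}Z'$. Since
$|Z_{12}|<|Z_{11}|$, we have
\[
 \gamma(A)=\gamma(\tilde A),\qquad \rho(A)=\rho(\tilde A)+\deg Z,\qquad
 \deg Z=-2\lim_{x\to\infty}x^{-1}\arg Z_{11}(x).
\]

\begin{Lemma}\label{const}
Let $A\in su(1,1)$ be constant with $|\beta|\le K$, and let $F:\R\to su(1,1)$ be
continuous and periodic with $\|F(x)\|\le\eps$. The following holds with $C$
depending only on $K$.
\begin{enumerate}
\item[i)] $|\rho(A+F)-\rho(A)|\le C(\sqrt\eps+\eps)$.
\item[ii)] If $\rho(A)\ne0$, there is a positive definite $S\in SU(1,1)$ with
$S^{-1}AS=-\frac i2\rho(A)\sigma_3$ and $\|S\|^2\le1+4K/|\rho(A)|$. Moreover
$\gamma(A+F)\le\eps\|S\|^2$.
\item[iii)] If $0<\delta\le1$ and $\xi\in\R$ satisfy $|\xi|\ge\delta$ and
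$|\xi\pm\rho(A)|\ge\delta$, then $\|(i\xi-\ad_A)^{-1}\|\le C\delta^{-3}$ on
$sl(2,\mathbb C)$.
\end{enumerate}
\end{Lemma}

\noindent{\bf Proof.}
By comparison in \eqref{prufer}, $\rho(A+F)$ lies between the rotation numbers
of the constant matrices obtained by replacing $\alpha$ with $\alpha\pm\eps$.
The explicit formula for these gives i).

In ii), take for $S$ the positive square root of $2iA\sigma_3/\rho(A)$. Then
$\|S\|^2=2\|A\|/|\rho(A)|$ and $|\alpha|\le|\rho(A)|/2+K$. The bound on $\gamma$
follows because $S^{-1}AS$ is skew-Hermitian.

For iii), put $A$ in triangular form by a unitary matrix. Conservation of the
Hilbert--Schmidt norm shows that the off-diagonal entry has modulus
$2\min(|\alpha|,|\beta|)\le2K$. So $\ad_A$ is a triangular $3\times3$ matrix
with bounded off-diagonal entries. Its eigenvalues are $0,\pm i\rho(A)$ if
$\rho(A)\neq0$, and are real otherwise. \QED

To a continuous $L$-periodic function $q$ we associate the Zakharov--Shabat
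system
\[
 \psi'=A_q(\lambda)\psi,\qquad
 A_q(\lambda)=\begin{pmatrix}-i\lambda&q\\ \bar q&i\lambda\end{pmatrix}.
\]
It is the eigenvalue equation of the self-adjoint operator
$D_q=i\sigma_3(\partial_x-A_q(0))$. For real $\lambda$, let $\rho_q(\lambda)$
and $\gamma_q(\lambda)$ be its rotation number and Lyapunov exponent. Let
$M(\lambda;x)$ be the transfer matrix from $x$ to $x+L$, and
$\Delta(\lambda)={\rm tr}\,M(\lambda;x)$.

We recall some Floquet theory, see \cite{GK,Ko}. The function $\rho_q$ is
continuous and nondecreasing. For $\xi\in(2\pi/L)\Z$, the set $\{\rho_q=\xi\}$ is
a compact interval $[\lambda_\xi^-,\lambda_\xi^+]$, possibly a point. Its
interior $G_\xi$ is the {\em gap} with label $\xi$, and there
$\Delta=2e^{iL\xi/2}\cosh(L\gamma_q)$. The complement of the gaps is the
spectrum of $D_q$, where $\gamma_q=0$ and $\Delta=2\cos(L\rho_q/2)$. The
function $\rho_q$ is strictly increasing on every interval of spectrum. By
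comparison in \eqref{prufer},
\begin{equation}\label{compare}
 \rho_{\tilde q}(\lambda-\eps)\le\rho_q(\lambda)\le\rho_{\tilde q}(\lambda+\eps)
 \qquad\hbox{if }\|q-\tilde q\|_{L^\infty}\le\eps.
\end{equation}
We also need the classical bounds
\begin{equation}\label{gaplength}
 |G_\xi|\le2\sup_{G_\xi}\gamma_q\le2\|q\|_{L^\infty}.
\end{equation}
The second follows from Gronwall's lemma. For the first, let $\lambda$ be the
midpoint of $G_\xi$, and let $e^{-\gamma_qx}\chi(x)$ be a Floquet solution with
$\chi$ of period $2L$. Then $(D_q-\lambda)\chi=i\gamma_q\sigma_3\chi$, so $D_q$
has a $2L$-periodic eigenvalue within distance $\gamma_q(\lambda)$ of $\lambda$.

We now turn to the wave. Set $w=V/\sqrt2$, so that
$w''+2ipw'+(1-p^2)w-2|w|^2w=0$. A direct calculation shows that the matrix
\begin{equation}\label{B}
 B=\begin{pmatrix}-ib&2(\lambda-p)w+iw'\\ 2(\lambda-p)\bar w-i\bar w'&ib\end{pmatrix},
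 \qquad b=2\Bigl(\lambda-\frac p2\Bigr)^2+|w|^2-\frac12,
\end{equation}
satisfies $B'=[A_w(\lambda),B]$. Its determinant is
\[
 P(\lambda)=4z^4-2z^2+2Jz+\tfrac14-E,\qquad z=\lambda-p/2,
\]
where $J=\Im(\overline WW')$ and $E=\frac12|W'|^2+\frac12|W|^2-\frac14|W|^4$. By
\cite[Section 2]{GH}, the cubic $y^3-2y^2+4Ey-2J^2$ has three roots
$0\le y_1<y_2<y_3$. Euler's formula for the quartic gives the roots of $P$ as
$z=(u_1+u_2+u_3)/\sqrt8$, where $u_j^2=y_j$ and $u_1u_2u_3=-\sqrt2J$. Hence $P$
has four distinct real roots $e_1<e_2<e_3<e_4$.

\begin{Proposition}\label{floquet}
There are $\xi_1<\xi_2$ in $(2\pi/T)\Z$ with the following properties.
\begin{enumerate}
\item[i)] $\rho_w=\xi_1$ on $[e_1,e_2]$, $\rho_w=\xi_2$ on $[e_3,e_4]$, and
$\gamma_w=0$ elsewhere.
\item[ii)] For each $\lambda\in\R$, a smooth map $Z_0:\R\to SU(1,1)$ with
$Z_0(x+T)=\pm Z_0(x)$ and $\deg Z_0\in\{\xi_1,\xi_2\}$ transforms $A_w(\lambda)$
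into a constant matrix $A_0$. Each $x$-derivative of $Z_0$ (including order
zero), and the off-diagonal entry of $A_0$, are bounded uniformly in $\lambda$.
\end{enumerate}
\end{Proposition}

\noindent{\bf Proof.}
The matrix $B$ never vanishes. Otherwise it would vanish for all $x$, and $|w|$
would be constant. If $P(\lambda)\le0$, the eigenspace of $B$ for the eigenvalue
$\sqrt{-P}$ in the real plane $\{(u,\bar u)\}$ is therefore a line. This line is
$T$-periodic in $x$, and it is transported by the system because
$B'=[A_w,B]$. Hence $\rho_w(\lambda)\in(2\pi/T)\Z$. By continuity, $\rho_w$ takes
constant values $\xi_1,\xi_2$ on the two intervals.

If $P(\lambda)>0$, let $S(x)$ be the matrix of Lemma \ref{const} ii) which
diagonalizes $B(x)$. It transforms $A_w$ into a matrix commuting with
$\sigma_3$, say $-i\alpha(x)\sigma_3$. Thus $\gamma_w(\lambda)=0$. In particular
$[e_2,e_3]$ lies in the spectrum, so $\xi_1<\xi_2$. This proves i).

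Write $\xi_j=2\pi n_j/T$, and choose a compact neighborhood of the $j$-th
interval on which $|\rho_w-\xi_j|\le\pi/T$. There the transfer matrix $M$ from
$0$ to $T$ satisfies $(-1)^{n_j}{\rm tr}\,M\ge0$. Let $TA_0$ be the principal
logarithm of $(-1)^{n_j}M$. It is bounded, and $|\rho(A_0)|\le\pi/T$. If $\Phi$
is the fundamental matrix with $\Phi(0)=I$, we set $Z_0=\Phi(x)e^{-xA_0}$. Then
$Z_0(x+T)=(-1)^{n_j}Z_0(x)$, so $\deg Z_0\in\xi_j+(4\pi/T)\Z$. As
$\deg Z_0=\rho_w-\rho(A_0)$ is within $2\pi/T$ of $\xi_j$, it equals $\xi_j$.

Outside these neighborhoods $P(\lambda)\ge c(1+\lambda^4)$. By \eqref{B}, the
functions $(1+|\lambda|)(S-I)$ and $\alpha-\lambda$ are then bounded, with all
their $x$-derivatives, uniformly in $\lambda$. If $\alpha_0$ is the mean value of
$\alpha$, we take
\[
 Z_0=S\exp\Bigl(-i\sigma_3\Bigl(\frac{\xi_1x}2+\int_0^x(\alpha-\alpha_0)\Bigr)\Bigr),
 \qquad A_0=-i\Bigl(\alpha_0-\frac{\xi_1}2\Bigr)\sigma_3.
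\]
This map has degree $\xi_1$, and ii) follows. \QED

\begin{Remark}\label{plane}
For a plane wave or for $W=0$, we choose $p$ so that $w$ is constant, and $T$ is
arbitrary. Then part ii) holds with $Z_0=I$, $\xi_1=0$ and $\xi_2=2\pi/T$. This
is the only property of the wave used in the proof of Theorem \ref{th1}.
\end{Remark}

\section{Orbital stability}\label{s:3}

The Galilean transformation $U(x,t)=\sqrt2\,e^{i(px-p^2t)}q(x-2pt,t)$ turns
\eqref{nls}, \eqref{data} into
\begin{equation}\label{qeq}
 iq_t+q_{xx}-2|q|^2q=0,\qquad q(\cdot,0)=q_0=w+v,\qquad v=R/\sqrt2.
\end{equation}
It maps the orbit of $W$ onto $\OO=\{e^{i\phi}w(\cdot-y):\phi,y\in\R\}$.

We first study periodic data. We assume that $\Gamma=(2\pi/L)\Z$ with
$L\in T\N$, and that $\Gamma$ carries a length such that, for some $\sigma\ge2$,
\begin{equation}\label{hyp}
 \kappa\,\ell(\xi)^{-\sigma}\le|\xi|\le\Lambda\,\ell(\xi)\quad(\xi\ne0),
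 \qquad \ell(2\pi/T)\le\Lambda.
\end{equation}
We set
\[
 a=18\sigma+m,\qquad s=5a.
\]
The constants $C,c,\epsilon_1$ below depend on $W,m,\kappa,\sigma,\Lambda$, but
{\em not on $L$, $\ell$ or $\lambda$}. The frequencies of length at most $N$ lie
in $[-\Lambda N,\Lambda N]$ and are $\kappa(2N)^{-\sigma}$-separated. Hence
\begin{equation}\label{count}
 \#\{\xi\in\Gamma:\ell(\xi)\le N\}\le CN^{\sigma+1},\qquad N\ge1.
\end{equation}

We use the following results of \cite{GK}, rescaled from period $1$ to period
$L$.
\begin{enumerate}
\item[(a)] There is a real analytic diffeomorphism
$q\mapsto(\zeta_\xi)_{\xi\in\Gamma}$ from $H^1(\R/L\Z)$ onto the space of complex
sequences with $\sum(1+\xi^2)|\zeta_\xi|^2<\infty$, such that
\[
 |\zeta_\xi|^2=I_\xi(q):=\frac{2L}\pi\int_{G_\xi}\gamma_q\,d\lambda.
\]
It is canonical: the flow of $i\partial_\theta q=X_\xi(q):=\delta I_\xi/\delta\bar q$
multiplies $\zeta_\xi$ by $e^{-i\theta}$ and fixes the other coordinates. One has
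$X_\xi=0$ if $G_\xi$ is empty, and otherwise
\begin{equation}\label{X}
 X_\xi(q)(x)=\pm\frac2\pi\int_{G_\xi}
 \frac{M_{12}(\lambda;x)}{\sqrt{\Delta(\lambda)^2-4}}\,d\lambda.
\end{equation}
\item[(b)] The function $\Delta$ and the Hamiltonian of \eqref{qeq} depend only
on the actions $I_\xi$. Moreover $\int_0^L|q|^2=\sum I_\xi$ and
$\int_0^Li\bar qq'=\sum\xi I_\xi$.
\item[(c)] For real $\lambda$, let $\chi(\lambda)=\Im(M_{11}+M_{12})(\lambda;0)$.
The zeros of $\chi$, which are the Dirichlet eigenvalues, consist of one point
$\mu_\xi$ in each interval $[\lambda_\xi^-,\lambda_\xi^+]$, and
\[
 \frac{\chi(\lambda)^2}{4-\Delta(\lambda)^2}=\frac14\prod_{\xi\in\Gamma}
 \frac{(\lambda-\mu_\xi)^2}{(\lambda-\lambda_\xi^-)(\lambda-\lambda_\xi^+)}.
\]
\end{enumerate}

For $\theta\in\R^\Gamma$, let $q_\theta$ be the function with coordinates
$e^{-i\theta_\xi}\zeta_\xi(q_0)$. By (a) and (b), all the $q_\theta$ have the
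same gaps, and the solution of \eqref{qeq} is $q(\cdot,t)=q_{t\Omega}$ for some
$\Omega\in\R^\Gamma$. Since mass and momentum generate the two symmetries, we
also have
\begin{equation}\label{sym}
 e^{-i\phi}q_\theta(\cdot+y)=q_{\theta'},\qquad \theta'_\xi=\theta_\xi+\phi+\xi y.
\end{equation}

\begin{Remark}\label{H1}
By Proposition \ref{floquet} and \eqref{sym}, $\OO$ is a torus on which only
$\zeta_{\xi_1}$ and $\zeta_{\xi_2}$ are nonzero. In Birkhoff coordinates, the
flow preserves the distance to this torus. The coordinate map and its inverse
are Lipschitz near this compact set. So (a) and (b) already give the $H^1$
estimate of \cite{GH} for each $L\in T\N$, but with constants depending on $L$.
\end{Remark}

Our goal is an estimate which does not depend on $L$. We write
$|\theta|_\T={\rm dist}(\theta,2\pi\Z)$, and we set $c_\xi=1$ if
$\xi\in\{\xi_1,\xi_2\}$ and $c_\xi=|v|_s$ otherwise.

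\begin{Proposition}\label{torus}
There is $\epsilon_1>0$ such that, if $|v|_s\le\epsilon_1$, then for all
$\theta,\theta'\in\R^\Gamma$,
\begin{equation}\label{lip}
 \|q_\theta-q_{\theta'}\|_{m,\infty}\le
 C\sum_{\xi\in\Gamma}c_\xi\,\jp\xi^{-14\sigma}\,|\theta_\xi-\theta'_\xi|_\T.
\end{equation}
In particular, the solution of \eqref{qeq} satisfies
\begin{equation}\label{perstab}
 \inf_{\tilde w\in\OO}\|q(\cdot,t)-\tilde w\|_{m,\infty}\le C|v|_s
 \qquad\hbox{for all }t\in\R.
\end{equation}
\end{Proposition}

The proof uses the following information on the gaps of $q_0$.

\begin{Proposition}\label{gaps}
There is $\epsilon_1>0$ such that, if $|v|_s\le\epsilon_1$, then for all
$\xi\ne\eta$ in $\Gamma$,
\[
 |G_\xi|\le Cc_\xi\,\jp\xi^{\sigma-a},\qquad
 {\rm dist}\bigl([\lambda_\xi^-,\lambda_\xi^+],[\lambda_\eta^-,\lambda_\eta^+]\bigr)
 \ge c\max(\jp\xi,\jp\eta)^{-3\sigma}.
\]
\end{Proposition}

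This is the technical part of the argument, and it is proved at the end of the
section. We first deduce Proposition \ref{torus} and Theorem \ref{th1} from it.

\medskip\noindent{\bf Proof of Proposition \ref{torus}.}
Let $q=q_\theta$ for some $\theta$, let $\lambda\in G_\xi$, and set
\[
 H(\lambda;x)=\frac{M(\lambda;x)-\frac12\Delta(\lambda)I}{\sqrt{\Delta(\lambda)^2-4}}
 \in su(1,1).
\]
We have $\|H\|=\max_\phi|\Im(H_{11}+e^{i\phi}H_{12})|$. Apply (c) to the
potentials $e^{i\phi}q(\cdot+x)$, which all have the same gaps. For $\eta\ne\xi$
and any $\mu_\eta\in[\lambda_\eta^-,\lambda_\eta^+]$,
\[
 \frac{(\lambda-\mu_\eta)^2}{(\lambda-\lambda_\eta^-)(\lambda-\lambda_\eta^+)}
 \le\exp\int_{G_\eta}\frac{d\mu}{|\mu-\lambda|}.
\]
Therefore
\begin{equation}\label{craig}
 \|H(\lambda;x)\|\le
 \frac{|G_\xi|}{2\sqrt{(\lambda-\lambda_\xi^-)(\lambda_\xi^+-\lambda)}}\,
 \prod_{\eta\ne\xi}\exp\Bigl(\frac12\int_{G_\eta}\frac{d\mu}{|\mu-\lambda|}\Bigr).
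\end{equation}

We estimate the sum of the integrals by Proposition \ref{gaps} and
\eqref{count}. The gaps with $\jp\eta>\jp\xi$ contribute at most
$C\sum|G_\eta|\jp\eta^{3\sigma}\le C$. The remaining gaps are disjoint, have
bounded total length, and lie at distance at least $c\jp\xi^{-3\sigma}$ from
$\lambda$. They contribute at most $6\sigma\log\jp\xi+C$. The product in
\eqref{craig} is thus at most $C\jp\xi^{3\sigma}$, and
\[
 \sup_{x\in\R}\int_{G_\xi}\|H(\lambda;x)\|\,d\lambda\le C\jp\xi^{3\sigma}|G_\xi|.
\]
Next, $\partial_xH=[A_q(\lambda),H]$. Also $|\lambda|\le C\jp\xi$ on $G_\xi$, by
\eqref{compare} applied to $q_0$ and $0$. From \eqref{X} we obtain, for
$0\le l\le m$,
\begin{equation}\label{Xbound}
 \|X_\xi(q)\|_{l,\infty}\le C_l\jp\xi^{3\sigma+l}|G_\xi|
 \le CC_l\,c_\xi\,\jp\xi^{-14\sigma}.
\end{equation}
Here $C_0$ is a constant, and for $l\ge1$, $C_l$ depends only on a bound for
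$\|q\|_{l-1,\infty}$.

We go from $\theta$ to $\theta'$ by rotating one coordinate at a time, through
the angle $|\theta_\xi-\theta_\xi'|_\T$. By (a), the resulting sequence converges
to $q_{\theta'}$ in $H^1$. Hence \eqref{Xbound} with $l=0$ gives \eqref{lip} in
the norm $\|\cdot\|_{0,\infty}$. By \eqref{count} the sum in \eqref{lip} is
bounded, and $\|q_0\|_{m,\infty}\le C$. So all the $q_\theta$ are uniformly
bounded, and we may use \eqref{Xbound} with $l=1$. Induction on $l$ gives
\eqref{lip}.

Finally, fix $t$. Since $\xi_1\ne\xi_2$, there are $\phi,y$ such that
$\phi+\xi_jy=t\Omega_{\xi_j}$ for $j=1,2$. By \eqref{sym} and \eqref{lip},
\[
 \|q(\cdot,t)-e^{-i\phi}q_0(\cdot+y)\|_{m,\infty}
 \le C|v|_s\sum_\xi\jp\xi^{-14\sigma}\le C|v|_s.
\]
As $\|q_0-w\|_{m,\infty}\le C|v|_s$, this proves \eqref{perstab}. \QED

\noindent{\bf Proof of Theorem \ref{th1}.}
Now let $\Gamma$ be any Diophantine frequency group, and set $\sigma=\tau+2$.

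{\em Periodic approximation.} Let $\Sigma\subset\Gamma\setminus\{0\}$ be a finite
symmetric set containing $2\pi/T$. The group it generates has a basis
$\nu_1,\dots,\nu_d$ with $\nu_1>0$ and $2\pi/T\in\nu_1\N$. Given a large integer
$n$, round each $\nu_j$ to the nearest multiple of $\nu_1/n$. This defines a
homomorphism $\xi\mapsto\xi'$ which fixes $2\pi/T$, and whose image is
$\Gamma'=(2\pi/L)\Z$ for some $L\in T\N$. On $\Sigma$ we have
$|\xi'-\xi|\le C_\Sigma/n$.

For $\eta\in\Gamma'$, let $\ell'(\eta)$ be the minimum of $\sum\ell(\eta_j)$ over
all representations $\eta=\sum\eta_j'$ with $\eta_j\in\Sigma$. This is a length.
Choose a minimal representation and set $\hat\eta=\sum\eta_j\in\Gamma$. The map
$\eta\mapsto\hat\eta$ is injective, and
\begin{equation}\label{lift}
 \ell(\hat\eta)\le\ell'(\eta),\qquad |\eta-\hat\eta|\le C_\Sigma\,\ell'(\eta)/n.
\end{equation}
Let $\eta\ne0$. If $C_\Sigma\ell'(\eta)/n\le\frac\kappa2\ell'(\eta)^{-\tau}$,
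then $|\eta|\ge\frac\kappa2\ell'(\eta)^{-\tau}$ by \eqref{dio}. Otherwise
$\ell'(\eta)^{\tau+1}>\kappa n/(2C_\Sigma)$. For large $n$ this forces
$\ell'(\eta)\ge C_\Sigma/\nu_1$, and then
\[
 |\eta|\ge\frac{\nu_1}n\ge\frac{\kappa\nu_1}{2C_\Sigma}\,\ell'(\eta)^{-\tau-1}
 \ge\frac\kappa2\,\ell'(\eta)^{-\tau-2}.
\]
So for large $n$, the pair $(\Gamma',\ell')$ satisfies \eqref{hyp} with constants
independent of $\Sigma$ and $n$. The norm of
$\sum_{\xi\in\Sigma\cup\{0\}}\hat v(\xi)e^{i\xi'x}$ with respect to $\ell'$ is at
most $|v|_s$. Thus Proposition \ref{torus} applies to this periodic perturbation.

{\em Existence and stability.} Let $\Sigma$ exhaust $\Gamma\setminus\{0\}$, and
take $n$ so large that also $C_\Sigma/n\to0$. The periodic data converge locally
uniformly to $q_0$. By \eqref{perstab} and the equation, the periodic solutions
are bounded in $\|\cdot\|_{m,\infty}$ and uniformly Lipschitz in $t$. A
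subsequence converges locally uniformly to a global solution $q$ of \eqref{qeq}.
Since $\OO$ is compact, \eqref{perstab} passes to the limit. This gives
\eqref{main}.

{\em Uniqueness.} The difference $u$ of two solutions with the same data
satisfies $|iu_t+u_{xx}|\le C|u|$ on a bounded time interval, where $u_x$ is
bounded. With $\chi_r(x)=1/\cosh(x/r)$, we find
\[
 \Bigl|\frac d{dt}\int\chi_r|u|^2\Bigr|
 \le C\int\chi_r|u|^2+\frac2r\int\chi_r|u||u_x|
 \le C\int\chi_r|u|^2+\frac Cr.
\]
Gronwall's lemma and the limit $r\to\infty$ give $u=0$.

{\em Almost periodicity.} A space-time translate of a periodic solution has the
form $(x,t)\mapsto q_{\theta+t\Omega}(x)$. The distance in $L^\infty(\R^2)$
between two translates is bounded by the right-hand side of \eqref{lip}. By
\eqref{count}, a family of translates with mutual distances greater than $\delta$
has at most $N(\delta)$ elements, where $N(\delta)$ is independent of $\Sigma$
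and $n$. This property passes to the locally uniform limit. So the translates of
$q$ form a totally bounded set, and $q$ is almost periodic by Bochner's
criterion. The same is then true of $U$. Finally, \eqref{sym}, \eqref{lip} and
\eqref{lift} give in the limit
\[
 \|q(\cdot+y,t)-q(\cdot,t)\|_{L^\infty}
 \le C\sum_{\xi\in\Gamma}\jp\xi^{-14\sigma}|\xi y|_\T.
\]
The series converges, because \eqref{count} also holds for $\Gamma$. By the
module containment criterion, the frequencies of $q(\cdot,t)$ lie in $\Gamma$.
\QED

\noindent{\bf Proof of Proposition \ref{gaps}.}
We return to the periodic setting \eqref{hyp}. The norms $|\cdot|_r$ extend to
matrix functions. The norm $|\cdot|_0$ is submultiplicative, and
$|FG|_s\le2^s(|F|_s|G|_0+|F|_0|G|_s)$.

Fix $\lambda\in\R$. The map $Z_0$ of Proposition \ref{floquet} transforms
$A_{q_0}(\lambda)$ into $A_0+F_0$, where $F_0$ is $L$-periodic and
$|F_0|_s\le C|v|_s$. Let $K$ bound the off-diagonal entry of $A_0$. Set
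$N_n=N_0^{(3/2)^n}$, where $N_0\ge4$ is a large constant, so that
$\sum_{j<n}N_j\le N_n$. Set $\eps=CN_0^a|v|_s$, so that
$|F_0|_s\le\eps N_0^{-a}$. Once $N_0$ is fixed, we choose $\epsilon_1$ to ensure
$\eps\le1$.

We claim that, for every $n$, some periodic map $Z_n$ transforms
$A_{q_0}(\lambda)$ into $A_n+F_n$. Here $A_n$ is constant with off-diagonal entry
bounded by $K+1$, $F_n$ is $L$-periodic, $\deg Z_n\in\Gamma$, and
\begin{gather}
 |F_n|_0\le\eps N_n^{-a},\qquad |F_n|_s\le\eps N_n^{s-2a},\label{ind1}\\
 \|Z_n\|_{L^\infty}^2\le\|Z_0\|_{L^\infty}^2N_n^{4\sigma},\qquad
 \ell(\deg Z_n-\deg Z_0)\le\sum_{j<n}N_j.\label{ind2}
\end{gather}
This is true for $n=0$. Assume it for $n$, and write $N=N_n$ and
$\delta=\frac\kappa2(2N)^{-\sigma}$. Then $|\xi|\ge2\delta$ whenever
$0<\ell(\xi)\le2N$.

We first remove a possible resonance. If $|\rho(A_n)-\xi|\ge\delta$ for all $\xi$
with $0<\ell(\xi)\le N$, we set $Z=I$ and $N'=N$. Otherwise
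$|\rho(A_n)-\xi_*|<\delta$ for some such $\xi_*$, and so $|\rho(A_n)|\ge\delta$.
We then take $S$ from Lemma \ref{const} ii), with $\|S\|^2\le CN^\sigma$, and we
set $Z=Se^{-i\xi_*x\sigma_3/2}$ and $N'=2N$. This map has degree $\xi_*$. It
transforms $A_n$ into $-\frac i2(\rho(A_n)-\xi_*)\sigma_3$, whose rotation number
has modulus less than $\delta$.

In both cases $Z$ transforms $A_n+F_n$ into $A+F$, where $F=Z^{-1}F_nZ$ and $A$
is a constant matrix with
\[
 |\xi|\ge\delta,\qquad|\xi\pm\rho(A)|\ge\delta\qquad\hbox{for }0<\ell(\xi)\le N'.
\]
Write $F=\hat F(0)+F^\flat+F^\sharp$, where $F^\flat$ contains the modes with
$0<\ell(\xi)\le N'$. Conjugation by $Z$ shifts frequencies by $0$ or $\pm\xi_*$,
so $F^\sharp$ involves only modes of $F_n$ with $\ell(\xi)>N$. Thus \eqref{ind1}
gives
\[
 |F|_0\le C\eps N^{\sigma-a},\qquad |F^\sharp|_0\le C\eps N^{\sigma-2a},\qquad
 |F|_s\le CN^\sigma(|F_n|_s+N^s|F_n|_0)\le C\eps N^{\sigma+s-a}.
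\]

By Lemma \ref{const} iii), the equation $Y'-[A,Y]=F^\flat$ has a unique solution
with modes in $0<\ell(\xi)\le N'$. It takes values in $su(1,1)$, and
$|Y|_r\le CN^{3\sigma}|F|_r$ for $r=0,s$. In particular $|Y|_0\le1/N$. The map
$e^Y$ has degree zero, and it transforms $A+F$ into $A_{n+1}+F_{n+1}$, where
\[
 A_{n+1}=A+\hat F(0),\qquad
 F_{n+1}=F^\sharp+\sum_{j\ge1}(-\ad_Y)^j\Bigl(\frac F{j!}-\frac{F^\flat}{(j+1)!}\Bigr).
\]
Consequently
\begin{align*}
 |F_{n+1}|_0&\le|F^\sharp|_0+C|Y|_0|F|_0\le C\eps N^{5\sigma-2a},\\
 |F_{n+1}|_s&\le C(|F|_s+|Y|_s|F|_0)\le C\eps N^{\sigma+s-a}.
\end{align*}
Since $a>10\sigma$ and $s>4a+2\sigma$, we obtain \eqref{ind1} for
$N_{n+1}=N^{3/2}$ if $N_0$ is large. The map $Z_{n+1}=Z_nZe^Y$ satisfies
\eqref{ind2}, because $\|Ze^Y\|^2\le CN^\sigma\le N^{2\sigma}$. At each step the
off-diagonal entry of the constant part grows by at most $CN_n^{\sigma-a}$, and
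the sum of these increments is less than $1$. The claim is proved.

We now bound the gaps. For $\xi\in\{\xi_1,\xi_2\}$ we use \eqref{gaplength} and
$\jp\xi\le C$. For any other $\xi$, let $\lambda\in G_\xi$. Then
$\xi\ne\deg Z_0$, so there is a largest $n\ge0$ with
$\sum_{j<n}N_j<\ell(\xi-\deg Z_0)$. For this $n$ we have
$\ell(\xi-\deg Z_0)\le2N_n$, hence $\jp\xi\le CN_n$. By \eqref{ind2}, the
rotation number
\[
 \rho(A_n+F_n)=\xi-\deg Z_n
\]
is a {\em nonzero} element of $\Gamma$, of length at most $3N_n$. Its modulus is
therefore at least $\kappa(3N_n)^{-\sigma}$. As $N_n^{-a/2}\ll N_n^{-\sigma}$,
Lemma \ref{const} i) gives $|\rho(A_n)|\ge cN_n^{-\sigma}$. Then Lemma
\ref{const} ii) gives
\[
 \gamma_{q_0}(\lambda)=\gamma(A_n+F_n)\le C\eps N_n^{\sigma-a}
 \le C|v|_s\jp\xi^{\sigma-a}.
\]
The bound on $|G_\xi|$ follows from \eqref{gaplength}.

It remains to separate the gaps. Let $0<h=|\lambda'-\lambda|\le1$, and let $n$ be
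the smallest integer with $N_n^{-a}\le h$. Either $n=0$ or $N_n\le h^{-3/(2a)}$.
Since $a\ge18\sigma$, we have $N_n^{4\sigma}\le Ch^{-1/3}$ in both cases. The map
$Z_n$ built for $\lambda$ transforms $A_{q_0}(\lambda')$ into
\[
 A_n+F_n-i(\lambda'-\lambda)Z_n^{-1}\sigma_3Z_n,
\]
which differs from $A_n$ by at most $Ch^{2/3}$. Lemma \ref{const} i) yields
$|\rho_{q_0}(\lambda')-\rho_{q_0}(\lambda)|\le Ch^{1/3}$. Since
$|\xi-\eta|\ge\kappa(\jp\xi+\jp\eta)^{-\sigma}$, the lower bound on the distance
follows. \QED

\section{The non-Diophantine case}\label{s:4}

To prove Theorem \ref{th2}, we take initial data which coincide, on two long
intervals, with two nearby waves rotating at different speeds. We show that the
solution follows both waves until their phases are opposite.

Here it is convenient to write $U=\sqrt2\,e^{i(px-t)}u$. Then
\begin{equation}\label{ueq}
 u_t=i\EE_0(u),\qquad\hbox{where}\quad
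 \EE_\omega(u)=u_{xx}+2ipu_x+(1+\omega-p^2)u-2|u|^2u.
\end{equation}
By \cite[Section 3]{GH}, there is a smooth family of $T$-periodic functions
$w_\omega$, defined for small $|\omega|$, with $w_0=w$ and
$\EE_\omega(w_\omega)=0$. Thus $e^{-i\omega t}w_\omega$ solves \eqref{ueq}.

The matrix \eqref{B} for $w_\omega$ is obtained by replacing the constant
$\frac12$ in $b$ with $\frac12(1+\omega)$. Its determinant $P_\omega$ has four
simple real roots close to $e_1,\dots,e_4$. So Proposition \ref{floquet} i)
holds for $w_\omega$, and by continuity the labels $\xi_1,\xi_2$ are the same.
In the upper half-plane we choose the square root for which
\[
 \sqrt{P_\omega(z)}=2z^2-2pz+\tfrac12(p^2-1-\omega)+O(1/z).
\]

We recall the trace formulas, see \cite{GK,Ko}. If $q$ is smooth and
$L$-periodic, its quasi-momentum
\[
 k_q(z)=z+\frac1\pi\int_\R\frac{\gamma_q(\lambda)}{\lambda-z}\,d\lambda
\]
is analytic in the upper half-plane and continuous up to the real axis, where it
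equals $\frac12\rho_q+i\gamma_q$. It has an asymptotic expansion
$k_q(z)\sim z-\sum_{l\ge1}\HH_l(q)z^{-l}$, uniformly in the closed half-plane.
The real numbers $\HH_l(q)$ are the mean values of the classical conserved
densities. In particular
\[
 \HH_1=\frac1{2L}\int_0^L|q|^2,\qquad \HH_2=\frac1{4L}\int_0^Li\bar qq',\qquad
 \HH_3=\frac1{8L}\int_0^L\bigl(|q'|^2+|q|^4\bigr).
\]
For $l\le5$, the densities are polynomials in $q,\bar q$ and their derivatives
of order at most two. They obey local conservation laws along \eqref{ueq}, with
polynomial fluxes involving derivatives of order at most three.

For a real polynomial $\Pi$ of degree at most two, let $-\FF_\Pi(q)$ be the
coefficient of $z^{-1}$ in the expansion of
$\Pi\sqrt{P_\omega}\,(k_q-k_{w_\omega})$. Then $\FF_\Pi$ is linear in $\Pi$. It
is a linear combination of the differences $\HH_l(q)-\HH_l(w_\omega)$ with
$l\le5$, and so it extends continuously to $H^2(\R/L\Z)$. For $\Pi=1$, the
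formulas above give the differential
\begin{equation}\label{dF}
 d\FF_1(q)g=-\frac1{2L}\Re\int_0^L\EE_\omega(q)\,\bar g\,dx.
\end{equation}

\begin{Lemma}\label{sumrule}
There are $\delta_1,c_1>0$ and a real quadratic polynomial $\Pi$, depending only
on $W$, with the following property. If $|\omega|$ is small, $L\in T\N$, and
$q\in H^2(\R/L\Z)$ is at $L^\infty$ distance less than $\delta_1$ from $\OO$,
then
\[
 \FF_\Pi(q)\pm c_1\FF_1(q)\ge0.
\]
\end{Lemma}

\noindent{\bf Proof.}
Let $\Pi$ be monic, with roots at the midpoints of $(e_1,e_2)$ and $(e_3,e_4)$.
For small $c_1$, the polynomial $\tilde\Pi=\Pi\pm c_1$ has roots $\mu_1,\mu_2$ in
the middle halves of these intervals. Let $\delta_1$ be one quarter of the length
of the shorter interval. By \eqref{compare}, we have $\rho_q(\mu_j)=\xi_j$.

By density we may assume that $q$ is smooth. We integrate
$\tilde\Pi\sqrt{P_\omega}\,(k_q-k_{w_\omega})$ around a large half-disc. The
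polynomial part of the expansion has real coefficients, so imaginary parts give
\[
 \pi\FF_{\tilde\Pi}(q)=\int_{P_\omega>0}\tilde\Pi\sqrt{P_\omega}\,\gamma_q\,d\lambda
 +\frac12\sum_{j=1}^2\int_{\mathcal I_j}\tilde\Pi\,\Im\sqrt{P_\omega}\,
 (\rho_q-\xi_j)\,d\lambda,
\]
where $\mathcal I_1,\mathcal I_2$ are the two intervals on which $P_\omega<0$.

On the five intervals determined by the roots of $P_\omega$, from left to right,
$\sqrt{P_\omega}$ is a positive multiple of $1,-i,-1,i,1$. Hence
$\tilde\Pi\sqrt{P_\omega}>0$ where $P_\omega>0$. On $\mathcal I_j$, the function
$\tilde\Pi\,\Im\sqrt{P_\omega}$ has the sign of $\lambda-\mu_j$. Also
$(\lambda-\mu_j)(\rho_q-\xi_j)\ge0$, because $\rho_q$ is nondecreasing. All the
integrands are therefore nonnegative. \QED

\noindent{\bf Proof of Theorem \ref{th2}.}
Let $\mathfrak m$ be the mean value of $|w|^2$, and set
\[
 \delta_0=\min\Bigl(\frac{\delta_1}2,\ \frac{\mathfrak m}{2\|w\|_{L^\infty}}\Bigr).
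\]
Below, $C$ may depend on $W$, $\Gamma$, $s$ and $K$. Fix a smooth $2\pi$-periodic
function $\beta:\R\to[-1,1]$ which equals $1$ on $[-1,1]$ and $-1$ on
$[\pi-1,\pi+1]$. For small nonzero $\eta\in\Gamma$, we take
\[
 u(x,0)=w_{\delta\beta(\eta x)}(x),\qquad \delta=K_1|\eta|^{1/3},
\]
where $K_1$ is a large constant. The perturbation is a smooth function of
$(\eta x,2\pi x/T)\in\T^2$, of size $O(\delta)$ in every space $C^r(\T^2)$. Hence
all its norms $|\cdot|_r$ are finite, and $|R|_s\le C\delta\jp\eta^s$.

We claim that, for a suitable $K_1$ and all small $\eta$, the solution cannot
satisfy the two bounds in the theorem. This forces
$CK_1|\eta|^{1/3}\jp\eta^s>\epsilon$ for all small nonzero $\eta\in\Gamma$, which
is \eqref{dio} with $\tau=3s$.

Suppose that both bounds hold. For each $t\ge0$, choose $\tilde w(t)\in\OO$ with
$\|u(t)-\tilde w(t)\|_{L^\infty}\le\delta_0$. Choose $L\in T\N$ with
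$1\le|\eta|L\le2$, and set $t_*=\pi/(2\delta)$. For each of the values
$\omega=\pm\delta$, there is an interval $I$ of length $L$ on which
$u(\cdot,0)=w_\omega$. Let $\chi,\chi_1$ be cutoff functions with values in
$[0,1]$, supported in the interior of $I$, with bounded derivatives. We take both
equal to $1$ at distance at least $1$ from the ends of $I$, and $\chi=1$ on the
support of $\chi_1$. Let $\tilde u(t)$ be the $L$-periodic function which equals
$\tilde w(t)+\chi(u(t)-\tilde w(t))$ on $I$.

Let $\GG$ be either of the functionals $\FF_\Pi\pm c_1\FF_1$. It is the mean
value of a conserved density, and the integral of this density over $I$ vanishes
for $u(\cdot,0)$. The flux is bounded, so at time $t$ the integral is $O(t)$.
Replacing $u(t)$ with $\tilde u(t)$ changes it by $O(1)$. Thus
\[
 \GG(\tilde u(t))\le C(1+t)/L.
\]
Let $g$ be $L$-periodic with $\|g\|_{2,\infty}\le C$. For small $|h|$, Lemma
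\ref{sumrule} and Taylor's formula give
\[
 0\le\GG(\tilde u+hg)\le\GG(\tilde u)+h\,d\GG(\tilde u)g+Ch^2.
\]
For $0\le t\le t_*$ we may take $h=\pm(t_*/L)^{1/2}$, which tends to zero with
$\eta$. We obtain $|d\GG(\tilde u)g|\le C(t_*/L)^{1/2}$. Subtracting the two
choices of $\GG$, we get the same bound for $d\FF_1(\tilde u)g$.

We apply this with $g=-i\chi_1e^{-i\omega t}w_\omega$. By \eqref{ueq} and
\eqref{dF}, the quantity
\[
 \mathcal J_\omega(t)=\frac1L\Re\int_I\chi_1\,e^{i\omega t}u\,\bar w_\omega\,dx
\]
satisfies $\mathcal J_\omega'=-2\,d\FF_1(\tilde u)g$. Therefore
\begin{equation}\label{slow}
 |\mathcal J_\omega(t_*)-\mathcal J_\omega(0)|\le C(t_*^3/L)^{1/2}\le CK_1^{-3/2}.
\end{equation}

As $\eta\to0$, we have $\mathcal J_\omega(0)=\mathfrak m+o(1)$. On the other hand
$e^{\pm i\delta t_*}=\pm i$, and the same function $\tilde w(t_*)$ approximates
$u(t_*)$ on both intervals. If $z_0$ is the mean value of $\tilde w(t_*)\bar w$,
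then
\[
 \mathcal J_{\pm\delta}(t_*)\le\Re(\pm iz_0)+\delta_0\|w\|_{L^\infty}+o(1).
\]
Adding these two inequalities and using \eqref{slow}, we find
\[
 2\mathfrak m\le2\delta_0\|w\|_{L^\infty}+CK_1^{-3/2}+o(1)
 \le\mathfrak m+CK_1^{-3/2}+o(1).
\]
This is false if $K_1$ is large and $\eta$ is small. The claim follows, and with
it Theorem \ref{th2}. \QED

\end{document}
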